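# Hartshorne's conjecture up to a constant factor for varieties not of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ with the following property. Every smooth complex projective variety $X\subset\mathbb P^{n+c}$ of dimension $n\ge Cc$ that is not of general type is a complete intersection. In particular, Hartshorne's conjecture for Fano manifolds holds up to the value of the constant. The proof combines the equations of lines through a point with an arithmetic argument showing that the Chern roots of the normal bundle are integers.

## 1. Introduction

Throughout, $X\subset\mathbb P^N$ is a smooth irreducible complex projective variety of dimension $n$ and codimension $c=N-n\geq1$, with hyperplane class $H$. Hartshorne [Ha] conjectured that $X$ is a complete intersection if $n>2c$. Ionescu and Russo singled out the Fano case as a separate problem [IR, Conjecture 3.2].

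**Previous results.** The conjecture is known under the following additional hypotheses.

* *Codimension two.* Fano and Calabi–Yau manifolds with $c=2$ and $n\ge4$ are complete intersections (Ballico–Chiantini [BC]; see also Park [Pa]).
* *Equations of low degree.* Ionescu and Russo [IR] proved the conjecture for varieties cut out by quadrics and classified the case $n=2c$. Watanabe [Wa] treated $n=2c-1$. For equations of degree at most $\delta\ge3$, Park [Pa, §4] needs $n$ to exceed a polynomial of degree $\delta$ in $c$.
* *Few equations.* See Faltings [Fa] and Netsvetaev [Ne].
* *Small degree.* Improving on Barth–Van de Ven, [BEL] and [Pa], Fedorov [Fe] recently proved that a nondegenerate $X$ with $\deg X\le n-1$ is a complete intersection or $G(2,5)$. By comparison, Fano manifolds of codimension $c$ can have degree about $(N/c)^c$.

To my knowledge, there was no $c\ge3$ for which Fano manifolds of codimension $c$ and sufficiently large dimension were known to be complete intersections. We prove this for every $c$, with a bound linear in $c$.

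**Main Theorem.** *There is an absolute constant $C$ such that, if $n\ge Cc$ and $X$ is not of general type, then $X$ is a complete intersection. In particular this holds for Fano and Calabi–Yau manifolds.*

Nothing is assumed about the degree, the equations or the Fano index. A linear bound is the best possible order of growth, as the Segre varieties $\mathbb P^1\times\mathbb P^{c}\subset\mathbb P^{2c+1}$ show. We do not reach the conjectured bound $n>2c$. One step uses a compactness argument, and we do not compute $C$.

**Corollary 1.** *There is an absolute constant $\varepsilon>0$ such that, if $\operatorname{Pic}X=\mathbb ZH$ and $-K_X=iH$ with $i\ge(1-\varepsilon)n$, then $X$ is a complete intersection.*

This corollary has no hypothesis on the codimension. Ionescu and Russo obtained such statements conditionally on their conjecture [IR, Proposition 3.6].

**Corollary 2.** *Suppose $n\ge Cc$ and $X$ is cut out scheme-theoretically by forms of degrees $d_1\ge d_2\ge\cdots$ with $d_1+\dots+d_c\le N+1$. Then $X$ is a complete intersection.*

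**Method.** We count tangency conditions for osculating lines through a point outside $X$. The Chern roots of the normal bundle replace the unknown degrees of the equations. The count resembles the one in [IR] and [Wa], where the lines on $X$ passing through a general point are cut out by the Taylor coefficients of only $c$ equations.

Lines through an outside point were used by Ran [Ra] and Brandigi [Br]. Producing equations by Riemann–Roch goes back to [BC], and our inductive framework is the one in [Fe, §4]. Positivity was combined with Schwarzenberger's conditions in codimension two in [HS]. The new ingredients are the integrality theorem of §3, the rigidity statement of §§4–5, and its use in §6 to satisfy some tangency conditions without losing dimension.

## 2. Chern roots

Assume $n\ge3c$. By the Barth–Larsen theorem ([La], [Laz, §3.2]):

* $\pi_i(\mathbb P^N,X)=0$ for $i\le n-c+1$;
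* $H^{2j}(X,\mathbb Z)=\mathbb ZH^j$ for $2j\le n-c$;
* $\operatorname{Pic}X=\mathbb ZH$.

Let $\mathcal N$ be the normal bundle and $E=\mathcal N(-1)$. The bundle $E$ is globally generated, and $c_j(E)=e_jH^j$ with $e_j\in\mathbb Z$. Define the *roots* $\alpha_1,\dots,\alpha_c\in\mathbb C$ by
$$\sum_{j=0}^c e_jz^j=\prod_{j=1}^c(1+\alpha_jz),$$
and put $a_j=\alpha_j+1$ and $s=e_1=\sum\alpha_j$. The roots are algebraic integers. Adjunction and the self-intersection formula give
$$K_X=(s-n-1)H,\qquad d:=\deg X=\prod_j a_j. \tag{2.1}$$
So $X$ is not of general type exactly when $s\le n+1$.

Schur classes of globally generated bundles are nonnegative [Laz, §8.3]. Hence the Schur polynomials satisfy
$$s_\lambda(\alpha_1,\dots,\alpha_c)\ge0\qquad\text{for }|\lambda|\le n. \tag{2.2}$$
In particular $0\le e_j\le s^j$, and every real root is nonnegative.

The Main Theorem follows from the next two results.

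**Theorem A.** *There is an absolute constant $C_0\geq 3$ such that, if $n\ge C_0c$ and $s\le n+1$, then all the roots are integers.*

**Theorem B.** *If $n\ge10^5c$, $s\le n+1$ and all the roots are integers, then $X$ is a complete intersection of type $(a_1,\dots,a_c)$.*

## 3. Proof of Theorem A

Suppose the theorem is false. Then there is a sequence of varieties with $n/c\to\infty$ and $s\le n+1$, each having a non-integral root. In particular $s>0$. All asymptotic notation in this section refers to this sequence, and we pass to subsequences freely.

### 3.1. Location of the roots

**Lemma 3.1.** *After passing to a subsequence, the following hold.*

1. *We have $\max|\alpha_j|=O(n)$. For each $\epsilon>0$, the number of $j$ with $|\alpha_j|\ge\epsilon n$ is bounded.*
2. *Let $l$ be fixed, and let $\theta_1,\dots,\theta_l$ be distinct roots with $\theta_a/n\to y_a$. Then the $y_a$ are real and nonnegative, and $\sum y_a\le1$.*

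*Proof.* Let $f^{\lambda/\mu}$ be the number of standard tableaux of shape $\lambda/\mu$. Pieri's rule gives
$$s^n=\sum_{|\lambda|=n}f^\lambda s_\lambda(\alpha),\qquad e_js^{n-j}=\sum_{|\lambda|=n}f^{\lambda/(1^j)}s_\lambda(\alpha).$$
Only partitions with at most $c$ rows contribute. For these, and for $1\le j\le c$, the formula of Okounkov and Olshanski [OO, §§8, 11] gives
$$\frac{f^{\lambda/(1^j)}}{f^\lambda}
=\frac{\sum_{i_1<\dots<i_j\le c}(\lambda_{i_1}+j-1)(\lambda_{i_2}+j-2)\cdots\lambda_{i_j}}{n(n-1)\cdots(n-j+1)}
\le\frac{(n+cj)^j}{j!\,(n-c)^j}.$$
By (2.2) and $s\le n+1$, once $n/c$ is large we obtain
$$0\le e_j/n^j\le(3/j+3c/n)^j .$$
So the polynomials $\prod(1+\alpha_jz/n)$ are uniformly bounded on each compact subset of $\mathbb C$. A subsequence converges locally uniformly to an entire function $\varphi=\sum\varphi_jz^j$, with $\varphi_0=1$ and $\varphi_1\le1$.

Each minor of the Toeplitz matrix $(e_{j-i})$ is zero or a skew Schur polynomial in the roots. It is therefore a nonnegative combination of Schur polynomials, and by (2.2) it is nonnegative once $n$ is at least its degree. Hence all minors of $(\varphi_{j-i})$ are nonnegative.

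By the theorem of Aissen, Edrei, Schoenberg and Whitney [AESW, Ed], a power series with this property and constant term $1$ has the form
$$\exp(\gamma z)\prod_i(1+x_iz)\Big/\prod_i(1-x_i'z),\qquad \gamma,x_i,x_i'\ge0,\quad \sum_i(x_i+x_i')<\infty.$$
Since $\varphi$ is entire, all $x_i'$ vanish. Also $\sum x_i\le\varphi_1\le1$. Both assertions now follow from Hurwitz's theorem, applied to the zeros $-n/\alpha_j$. ∎

### 3.2. Integrality conditions

Put $m=\lfloor(n-c)/2\rfloor$. A polynomial $g\in\mathbb Q[x]$ is *integer-valued* if $g(\mathbb Z)\subset\mathbb Z$.

**Lemma 3.2.** *Let $g$ be integer-valued. Then $\sum_jg(\alpha_j)$ lies in $\mathbb Z$ if $\deg g\le m$, and in $\mathbb Z[1/d]$ if $\deg g\le n$.*

*Proof.* It suffices to treat $b_u=\sum_j\binom{\alpha_j}{u}$. Let $\xi=[\mathcal O(1)]-[\mathcal O]$ and $\eta=\operatorname{ch}\xi=\exp(H)-1$. Then
$$\operatorname{ch}E=\sum_j(1+\eta)^{\alpha_j}=\sum_ub_u\eta^u.$$

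A linear embedding $\mathbb P^m\to\mathbb P^N$ is homotopic to a continuous map into $X$, by Barth–Larsen. Pull $E$ back along this map. The topological $K$-group of $\mathbb P^m$ is $\mathbb Z[\xi]/(\xi^{m+1})$, so $b_u\in\mathbb Z$ for $u\le m$. These are Schwarzenberger's conditions.

For $u\le n$, Riemann–Roch on $X$ gives
$$\chi(E\otimes\xi^{n-u})=d\,b_u+\sum_{v<u}b_v\,\chi(\xi^{n-u+v}).$$
By induction on $u$, we get $b_u\in\mathbb Z[1/d]$. ∎

Let $\theta_1,\dots,\theta_l$ be the distinct non-integral roots, with multiplicities $\mu_1,\dots,\mu_l$. They are irrational and form a Galois-stable set, so $2\le l\le c$. For a polynomial $g$, put
$$\Delta(g)=\det\left(\sum_{a=1}^l\mu_a\,g(\theta_a)\binom{\theta_a}{u}\binom{\theta_a}{v}\right)_{0\le u,v<l}.$$
Factoring the matrix gives
$$\Delta(g)=\Delta(1)\prod_ag(\theta_a),\qquad \Delta(1)=\Big(\prod_a\mu_a\Big)\det\left(\binom{\theta_a}{u}\right)^2\ne0. \tag{3.1}$$

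Put $U=m-2c=(\tfrac12+o(1))n$. The integral roots contribute integers to the sums in Lemma 3.2. So for integer-valued $g$,
$$\Delta(g)\in\mathbb Z\ \text{ if }\deg g\le U,\qquad \Delta(g)\in\mathbb Z[1/d]\ \text{ if }\deg g\le2U. \tag{3.2}$$
Since $|\binom\theta u|\le2^{|\theta|+u}$, $\mu_a\le c$ and $l!\le c^l$, we also have
$$|\Delta(1)|\le\prod_a c^3\,4^{|\theta_a|+c}. \tag{3.3}$$

Let $\kappa=\lfloor U/2\rfloor=(\tfrac14+o(1))n$. For $k\in\{\kappa,2\kappa\}$, consider the integer-valued polynomial
$$g_k(x)=\binom{x+k}{2k}=\pm\frac{x(x+k)}{k^2\binom{2k}{k}}\prod_{u=1}^{k-1}\Big(1-\frac{x^2}{u^2}\Big).$$
It does not vanish at any $\theta_a$. For $\theta=\theta_a$ we claim
$$\log|g_k(\theta)|\le-k\log4+O(\log n)+\begin{cases}\pi|\theta|&\text{always},\\ 2|\theta|&\text{if }|\arg\theta|\le\pi/6.\end{cases} \tag{3.4}$$
The first bound follows from the product formula for $\sinh$. For the second, note that $|1-\zeta|\le\max(1,|\zeta|)$ when $|\arg\zeta|\le\pi/3$. The product over $u$ then has modulus at most $\max_v(|\theta|^v/v!)^2\le\exp(2|\theta|)$.

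### 3.3. The contradiction

We may assume that $l\to\infty$ or that $l$ is constant.

**Case 1: $l\to\infty$.** Lemma 3.1(1) gives $\frac1l\sum|\theta_a|=o(n)$. Since $c=o(n)$, formulas (3.1), (3.3) and (3.4) give
$$\tfrac1l\log|\Delta(g_\kappa)|\le-\kappa\log4+o(n)<0 .$$
But $\Delta(g_\kappa)$ is a nonzero integer by (3.1) and (3.2), a contradiction.

**Case 2: $l\ge3$ is constant.** Now $|\Delta(1)|\le n^{O(1)}$ by (3.1).

We first show that $d$ has $o(n/\log n)$ distinct prime factors. Fix $\epsilon>0$. By Chebyshev's estimate there are $O(\epsilon n/\log n)$ primes up to $\epsilon n+1$. By (2.1), a larger prime factor of $d$ divides either the nonzero integer $\prod_a(1+\theta_a)$, or $1+\alpha_j$ for one of the boundedly many integral roots $\alpha_j>\epsilon n$. These integers have size $n^{O(1)}$, so they have boundedly many prime factors exceeding $\epsilon n$. Letting $\epsilon\to0$ proves the claim.

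Let $B$ be the largest divisor of $\binom{4\kappa}{2\kappa}$ composed of primes dividing $d$. Every prime power dividing $\binom{4\kappa}{2\kappa}$ is at most $4\kappa\le n$. Hence $\log B=o(n)$.

Consider the nonzero number $B^l\Delta(1)\Delta(g_{2\kappa})$. By (3.2), it is integral at the primes not dividing $d$. By (3.1),
$$\binom{4\kappa}{2\kappa}^{l}\Delta(1)\Delta(g_{2\kappa})=\Delta\left(\binom{x+2\kappa}{2\kappa}\right)\Delta\left(\binom{x}{2\kappa}\right),$$
and the right side is an integer by (3.2). So the number is also integral at the primes dividing $d$, and it is a nonzero integer.

We may assume $\theta_a/n\to y_a$ for each $a$, so that Lemma 3.1(2) applies. Use the first bound of (3.4) when $y_a=0$ and the second when $y_a>0$. This gives
$$0\le\log|B^l\Delta(1)\Delta(g_{2\kappa})|\le\Big(-l\log2+2\sum_a y_a+o(1)\Big)n\le(2-3\log2+o(1))\,n.$$
This is impossible, since $3\log2>2$.

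**Case 3: $l=2$.** Here $\theta_1,\theta_2$ are conjugate quadratic integers with the same multiplicity $\mu\le c$. Let $Q$ be their minimal polynomial and $D=(\theta_1-\theta_2)^2$, so $|D|=O(n^2)$. Let $\psi$ be the primitive quadratic character of $\mathbb Q(\theta_1)$. Its conductor divides $D$. Put $q=\mu|D|$.

Let $p\le U$ be a prime not dividing $q$. By (3.2),
$$\Delta\left(\binom xp\right)=\frac{\mu^2D\,Q(0)Q(1)\cdots Q(p-1)}{(p!)^2}\in\mathbb Z.$$
So $Q$ has a root modulo $p$. As $p\nmid D$, the prime $p$ splits in $\mathbb Q(\theta_1)$, that is, $\psi(p)=1$. Thus $\psi(u)=1$ for every $u\le U$ prime to $q$. Since $q=O(n^3)$,
$$\sum_{u\le U,\ (u,q)=1}\psi(u)=\#\{u\le U:(u,q)=1\}=n^{1-o(1)}.$$

Burgess's inequality [Bu] gives $|\sum_{u\le V}\psi(u)|\ll_\epsilon V^{1/2}|D|^{3/16+\epsilon}$ for all $V$. Möbius inversion over the $n^{o(1)}$ divisors of $q$ then bounds the displayed sum by $n^{7/8+o(1)}$. This contradiction proves Theorem A. ∎

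## 4. A lemma on rational functions

In this section $\alpha_j$ and $\beta$ are arbitrary real numbers. We write $h_j$ for the complete symmetric polynomial of degree $j$.

**Lemma 4.1.** *Let $0\le q<c$, and suppose*
$$0\le\beta,\alpha_1,\dots,\alpha_q<\rho<\alpha_{q+1},\dots,\alpha_c.$$
*Let $P=\prod_{j=1}^c(x-\alpha_j)$, and let $R$ be monic of degree $c-q-1$. Expand $F=R/P$ at infinity as $\sum_{j\ge0}u_jx^{-q-1-j}$. If $|u_j|\le h_j(\beta,\alpha_1,\dots,\alpha_q)$ for $0\le j\le t$, then $t<16\sigma$, where*
$$\sigma=c+\frac\rho{\rho-\beta}+\sum_{j=1}^c\frac\rho{|\rho-\alpha_j|}.$$

*Proof.* After rescaling we may assume $\rho=1$. Suppose $t\ge16\sigma$. Put
$$P_-=\prod_{j\le q}(x-\alpha_j),\qquad J=q+1+t,\qquad F_0=\sum_{j\le t}u_jx^{-q-1-j},\qquad G=x^J(F-F_0).$$
Both $F$ and $G$ belong to the space $\mathcal R$ of functions $Q/P$ with $Q$ a polynomial of degree less than $c$. The hypothesis gives
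$$|F_0(x)|\le A:=\frac1{(1-\beta)P_-(1)}\qquad\text{for }|x|\ge1.$$

*Step 1: comparing two circles.* Let $\delta=1/(2\sigma)$ and $\tau=1+\delta$. Then $\alpha_j-1\ge2\delta$ for $j>q$. Write $\|\cdot\|_r$ for the maximum modulus on $|x|=r$. For $\Phi\in\mathcal R$, cancel the poles by Blaschke factors and apply the maximum principle. This gives the Bernstein–Walsh type inequalities
$$|\Phi(x)|\le\|\Phi\|_1\prod_{j>q}\frac{|\alpha_jx-1|}{|x-\alpha_j|}\qquad(|x|\ge1), \tag{4.1}$$
$$|\Phi(x)|\le\|\Phi\|_\tau\prod_{j\le q}\frac{|\tau^2-\alpha_jx|}{\tau|x-\alpha_j|}\qquad(|x|\le\tau). \tag{4.2}$$
On $|x|=\tau$, each factor in (4.1) is largest at $x=\tau$, where it is at most $1+2\delta\big(1+\frac2{\alpha_j-1}\big)$. On $|x|=1$, each factor in (4.2) is largest at $x=1$, where it is at most $1+\frac{2\delta}{1-\alpha_j}$. With $\mathrm e=\exp(1)$, it follows that
$$\|\Phi\|_\tau\le \mathrm e^2\|\Phi\|_1,\qquad\|\Phi\|_1\le \mathrm e\|\Phi\|_\tau.$$
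Therefore
$$\|G\|_1\le A+\mathrm e\|F\|_\tau\le A+\mathrm eA+\mathrm e^3\tau^{-J}\|G\|_1.$$
Since $\tau^J\ge\exp(J\delta/2)\ge\mathrm e^4$, we conclude that $\|G\|_1\le8A$.

*Step 2: a residue computation.* The residues of $FP_-=R/\prod_{j>q}(x-\alpha_j)$ sum to $1$, and $F_0P_-$ is holomorphic away from $0$. Let $\Gamma$ be the positively oriented boundary of the sector $|\arg(x-1)|\le\pi/4$. Then
$$1=\frac1{2\pi i}\int_\Gamma x^{-J}G(x)P_-(x)\,dx, \tag{4.3}$$
because the integrand is $O(|x|^{-t-2})$ at infinity.

Write $x=1+y\exp(\pm i\pi/4)$ with $y\ge0$. Then $|x|^2\ge1+y$, and $|x-\alpha_j|\ge(\alpha_j-1)/\sqrt2$ for $j>q$. Using $\alpha_jx-1=(\alpha_j-x)+(\alpha_j+1)(x-1)$, we get
$$\frac{|\alpha_jx-1|}{|x-\alpha_j|}\le1+\sqrt2\Big(1+\frac2{\alpha_j-1}\Big)y\qquad(j>q).$$
For $j\le q$ we have
$$\frac{|x-\alpha_j|}{1-\alpha_j}\le1+\frac y{1-\alpha_j}.$$
Since $1+by\le(1+y)^b$ for $b\ge1$, the product of these $c$ quantities is at most $(1+y)^{3\sigma}$. By (4.1) and Step 1, $|GP_-|\le8\sigma(1+y)^{3\sigma}$ on $\Gamma$. Now (4.3) gives
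$$1\le\frac{8\sigma}\pi\int_0^\infty(1+y)^{3\sigma-J/2}\,dy\le\frac{8\sigma}{\pi(5\sigma-1)}\le\frac2\pi,$$
a contradiction. ∎

## 5. Maps from the normal bundle to line bundles of small degree

In §§5–6 we assume the hypotheses of Theorem B. Order the roots so that $0\le\alpha_1\le\dots\le\alpha_c$, and put $w=5000$.

Let $V=\mathbb C^{N+1}$, and let $I_X\subset S=\mathbb C[x_0,\dots,x_N]$ be the ideal of $X$. The bundle $E^*=\mathcal N^*(1)$ is a subbundle of $V^*\otimes\mathcal O_X$. The gradient $\nabla g$ of a form $g\in I_X$ of degree $b$ is a section of $\mathcal N^*(b)$, or equivalently a map $E\to\mathcal O_X(b-1)$.

We will prove the following statement by induction on $r$.

> $(H_r)$ There are forms $f_1,\dots,f_r\in I_X$ of degrees $a_1,\dots,a_r$ whose gradients are linearly independent at every point of $X$.

**Proposition 5.1.** *Assume $(H_r)$ with $r<c$, and suppose $\alpha:=\alpha_{r+1}\ge4w$. Let $T\subset X$ be an irreducible closed subvariety of dimension $t\ge n/2$. Let $\beta$ be an integer with $0\le\beta\le\alpha-2w$. Then every map $\gamma:E|_T\to\mathcal O_T(\beta)$ has the form $\sum_{j\le r}\lambda_j\nabla f_j$, with $\lambda_j\in H^0(T,\mathcal O_T(\beta-\alpha_j))$.*

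*Proof.* *Step 1: choosing $\rho$.* Let $\rho$ range over the $w$ elements of $\frac12+\mathbb Z$ in the interval $(\alpha-w,\alpha)$. We bound the average of the quantity $\sigma$ of Lemma 4.1.

* We have $\rho/(\rho-\beta)\le(n+1)/w$, since $\alpha\le s\le n+1$.
* If $\alpha_j\le\alpha/2$, then $\rho/|\rho-\alpha_j|\le3$, since $\rho\ge3\alpha/4$.
* If $\alpha_j>\alpha/2$, then $\rho\le2\alpha_j$. As $\alpha_j$ is an integer, the average of $1/|\rho-\alpha_j|$ is at most $4(1+\log w)/w$.

Since $\sum\alpha_j\le n+1$, we can choose $\rho$ with
$$\sigma\le4c+(n+1)\frac{9+8\log w}{w}<\frac n{32}. \tag{5.1}$$

Let $q$ be the number of roots less than $\rho$, so $q\le r$. Let $E'$ be the kernel of the surjection
$$(\nabla f_1,\dots,\nabla f_q):E\to\bigoplus_{j\le q}\mathcal O_X(\alpha_j).$$
It suffices to show that $\gamma$ vanishes on $E'|_T$. Suppose it does not.

*Step 2: a globally generated quotient.* The image $\gamma(E'|_T)$ equals $\mathfrak a\otimes\mathcal O_T(\beta)$ for a nonzero ideal sheaf $\mathfrak a$. Choose a projective resolution $\pi:\widetilde T\to T$ with $\mathfrak a\mathcal O_{\widetilde T}=\mathcal O(-D)$, where $D$ is an effective divisor, possibly zero.

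The kernel $K$ of the surjection $\pi^*E'\to\mathcal O(\beta H-D)$ is a subbundle of $\pi^*E$ of rank $c-q-1$. The quotient $M=\pi^*E/K$ is globally generated, with Chern roots $\beta H-D,\ \alpha_1H,\dots,\alpha_qH$. Its Segre series $\Sigma(z)=\sum_j h_j(M)z^j$ therefore has two expressions:
$$\Sigma(z)=\frac{\sum_j(-1)^jc_j(K)z^j}{\prod_{j\le c}(1-\alpha_jHz)}=\frac1{(1-(\beta H-D)z)\prod_{j\le q}(1-\alpha_jHz)}. \tag{5.2}$$

For a class $\zeta$ of codimension $j\le t$ on $\widetilde T$, put $L(\zeta)=\int\zeta H^{t-j}\big/\int H^t$. Let $u_j=L(h_j(M))$, and define the monic polynomial
$$R(x)=\sum_{j=0}^{c-q-1}(-1)^jL(c_j(K))\,x^{c-q-1-j}.$$
By the first expression in (5.2), $u_0,\dots,u_t$ are the initial coefficients of $R/P$, in the notation of Lemma 4.1.

The second expression in (5.2) gives
$$\frac1{(1-\beta Hz)\prod_{j\le q}(1-\alpha_jHz)}-\Sigma(z)=\frac{Dz\,\Sigma(z)}{1-\beta Hz}.$$
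The class $h_j(M)$ is the push-forward of a power of the nef tautological class on $\mathbb P(M)$. Also $H$ is nef and $D$ is effective. So $L(h_j(M))\ge0$ for $j\le t$, and $L(D\,h_j(M))\ge0$ for $j<t$. Applying $L$ to the last identity yields
$$0\le u_j\le h_j(\beta,\alpha_1,\dots,\alpha_q)\qquad(0\le j\le t).$$
Lemma 4.1 and (5.1) now give $t<16\sigma<n/2$, a contradiction. ∎

## 6. Osculating lines and the proof of Theorem B

The statement $(H_0)$ is trivial. Assume $(H_r)$, and let $Y$ be the scheme defined by $f_1,\dots,f_r$. It is smooth of codimension $r$ along $X$. Every component of $Y$ has dimension at least $n\ge c$, and so meets $X$. Hence $Y$ is a generically reduced complete intersection, and the ideal $(f_1,\dots,f_r)$ is radical.

If $r=c$, the same argument shows that $Y=X$, which proves the theorem. So assume $r<c$, and put
$$k=a_{r+1},\qquad c'=c-r.$$
We must prove $(H_{r+1})$.

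### 6.1. A new equation

Let $Z\subset\mathbb P^N$ be a smooth complete intersection of type $(a_1,\dots,a_c)$. Then $X$ and $Z$ have the same degree, and their Chern classes are the same polynomials in $H$. Since $s\le n+1$ and $k\geq1$, Kodaira vanishing and Riemann–Roch give $h^0(\mathcal O_X(k))=h^0(\mathcal O_Z(k))$. Therefore
$$\dim(S/I_X)_k\le h^0(\mathcal O_Z(k))=\dim(S/I_Z)_k<\dim\big(S/(f_1,\dots,f_r)\big)_k.$$
So there is a form $f\in I_X$ of degree $k$ outside the radical ideal $(f_1,\dots,f_r)$. Fix a vector $p\in V$ with
$$f_1(p)=\dots=f_r(p)=0,\qquad f(p)\ne0.$$

Let $\mathcal N'$ be the kernel of $\mathcal N\to\bigoplus_{j\le r}\mathcal O_X(a_j)$. It has rank $c'$ and total Chern class $\prod_{j>r}(1+a_jH)$. If the image of $\nabla f$ in $H^0(\mathcal N'^*(k))$ vanishes nowhere, then $f_{r+1}=f$ gives $(H_{r+1})$.

**Assume from now on that this section has a zero.** We will find a line through $p$ on which $f$ vanishes to order $k+1$. This contradicts $f(p)\neq 0$.

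### 6.2. Tangency conditions

For a form $g$ of degree $b$, write
$$g(x+zp)=\sum_ug^{(u)}(x)z^u.$$
Here $g^{(u)}$ is a form of degree $b-u$, and $g^{(b)}=g(p)$.

A *subvariety* will mean a nonempty, closed, reduced and irreducible one. For a subvariety $T\subset X$, consider the following conditions, in which $x$ ranges over the nonzero vectors of the cone over $T$.

* $(C_m)$: $\ g(x+zp)\equiv0\pmod{z^m}$ for all $g\in I_X$.
* $(D_i)$: there are sections $\lambda_{j,u}\in H^0(T,\mathcal O_T(k-a_j-u))$, for $j\le r$ and $0\le u<i$, such that, with $\lambda_j=\sum_u\lambda_{j,u}(x)z^u$,
$$\nabla f(x+zp)-\sum_{j\le r}\lambda_j\nabla f_j(x+zp)\equiv0\pmod{z^i}. \tag{6.1}$$
* $(Y)$: $\ f_j(x+zp)=0$ identically in $z$, for all $j\le r$.

All three conditions pass to subvarieties, and $(C_1)$ always holds.

**Lemma 6.1.** *If $m\ge i\geq1$ and $m+i=k+1$, no subvariety satisfies $(C_m)$, $(D_i)$ and $(Y)$.*

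*Proof.* Fix $x$ over such a subvariety, and put $\Phi=f-\sum\lambda_j(x,z)f_j\in I_X[z]$. The cone over $X$ is smooth at $x$. So by $(C_m)$ it contains a formal arc $y(z)\equiv x+zp\pmod{z^m}$. Taylor's formula gives
$$0=\Phi(y(z))\equiv\Phi(x+zp)+\nabla\Phi(x+zp)\cdot\big(y(z)-x-zp\big)\pmod{z^{2m}}.$$
By $(D_i)$, the second term is divisible by $z^{m+i}$. By $(Y)$, the first term equals $f(x+zp)$. Hence $z^{k+1}$ divides $f(x+zp)$. But the coefficient of $z^k$ in $f(x+zp)$ is $f(p)\ne0$. ∎

We will use the following standard fact. Let a bundle of rank $b\le\dim T$ on $T$ have top Chern class a nonzero multiple of $H^b$. Then every section has a zero, and hence vanishes on a subvariety of codimension at most $b$ in $T$.

**Lemma 6.2.** *Let $1\le m<k$ and $b_m=\#\{j:a_j>m\}$. If $T$ satisfies $(C_m)$ and $\dim T\ge b_m$, then some subvariety of codimension at most $b_m$ in $T$ satisfies $(C_{m+1})$.*

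*Proof.* By $(C_m)$, the map $g\mapsto g^{(m)}|_T$ on $I_X$ is $S$-linear. It therefore defines a section $\nu$ of $\mathcal N(-m)|_T$. Condition $(C_{m+1})$ holds where $\nu$ vanishes.

For $j\le r$ with $a_j\le m$ we have $f_j^{(m)}=0$, because $f_j(p)=0$. For each of the other $b_m-c'$ indices $j\le r$, the form $f_j^{(m)}$ has positive degree. Pass to a subvariety of codimension at most $b_m-c'$ on which these forms vanish.

There $\nu$ is a section of $\mathcal N'(-m)$. The top Chern class of this bundle is $\prod_{j>r}(a_j-m)\,H^{c'}$, and the coefficient is nonzero because $m<k$. So $\nu$ vanishes in further codimension at most $c'$. ∎

**Lemma 6.3.** *Suppose $T$ satisfies $(C_{i+1})$ and $(D_i)$, with $i\ge1$.*

1. *If $\dim T\ge c'$, then some subvariety of codimension at most $c'$ in $T$ satisfies $(D_{i+1})$.*
2. *If $\dim T\ge n/2$, $k>4w$ and $2w\le i<k$, then $T$ itself satisfies $(D_{i+1})$.*

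*Proof.* Let $\gamma\in H^0(T,V^*\otimes\mathcal O_T(k-1-i))$ be the coefficient of $z^i$ on the left side of (6.1). We first show that $\gamma$ is a section of $\mathcal N^*(k-i)|_T$.

Fix $x$. By $(C_{i+1})$, the arc $x+zp$ modulo $z^{i+1}$ lies in the cone over $X$. Along this arc, the conormal bundle of the cone pulls back to a direct summand of $V^*\otimes\mathbb C[z]/(z^{i+1})$. That summand contains the gradients of $f$ and of the $f_j$, so it contains $z^i\gamma(x)$. Thus $\gamma(x)$ lies in the conormal space at $x$. Since $T$ is reduced, the claim follows.

Now suppose $\gamma=\sum_{j\le r}\lambda_{j,i}\nabla f_j$ on some subvariety. Adding $\lambda_{j,i}z^i$ to $\lambda_j$ then gives $(D_{i+1})$ on that subvariety.

For (1), such an expression exists on any subvariety where the image of $\gamma$ in $\mathcal N'^*(k-i)$ vanishes. This bundle has top Chern class $\prod_{j>r}(k-i-a_j)\,H^{c'}$, and the coefficient is nonzero because $a_j\ge k$ for $j>r$.

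For (2), such an expression exists on all of $T$, by Proposition 5.1 with $\alpha=k-1$ and $\beta=k-1-i$. ∎

### 6.3. Counting conditions

By assumption, the image of $\nabla f$ in $\mathcal N'^*(k)$ has a zero. A component of its zero locus has codimension at most $c'$ in $X$ and satisfies $(D_1)$.

We shrink this subvariety step by step. The *cost* of a step is the stated upper bound for the dimension it loses, so $(D_1)$ costs $c'$. If the total cost is at most $n$, the dimension hypotheses of Lemmas 6.2 and 6.3(1) hold at every step, and the final subvariety is nonempty.

For $m\le k$, imposing $(C_2),\dots,(C_m)$ costs
$$\sum_{u=1}^{m-1}b_u=\sum_{j\le r}\min(\alpha_j,m-1)+(m-1)c'.$$
After that, $(Y)$ requires the vanishing of the forms $f_j^{(u)}$ with $j\le r$ and $m\le u<a_j$. These have positive degree, so each costs $1$. Hence $(C_m)$ and $(Y)$ together cost
$$\sum_{j\le r}\alpha_j+(m-1)c'. \tag{6.2}$$

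**Case $k\le4w+2$.** Take $i=1$ and $m=k$. The total cost of $(D_1)$, $(C_k)$ and $(Y)$ is
$$\sum_{j\le r}\alpha_j+kc'\le kc\le n.$$
This contradicts Lemma 6.1.

**Case $k\ge4w+3$.** Take $i=2w+2$ and $m=k-2w-1$, so that $m\ge i$ and $m+i=k+1$. Impose the conditions in the order
$$(D_1),\ (C_2),\ (D_2),\ \dots,\ (C_{2w+2}),\ (D_{2w+2}),$$
followed by the remaining conditions up to $(C_m)$, and finally $(Y)$.

Each of $(D_1),\dots,(D_{2w})$ costs $c'$. When we come to $(D_{2w+1})$ and $(D_{2w+2})$, the cost so far is at most $(4w+1)c\le n/2$. By Lemma 6.3(2), these two conditions cost nothing.

Since $\alpha_j\ge k-1$ for $j>r$, formula (6.2) shows that the total cost is
$$\sum_{j\le r}\alpha_j+(m-1+2w)c'=\sum_{j\le r}\alpha_j+(k-2)c'\le s-c'\le n.$$
Again this contradicts Lemma 6.1.

So the image of $\nabla f$ has no zero, and $(H_{r+1})$ holds. This proves Theorem B. Together with Theorem A, it gives the Main Theorem with $C=\max(C_0,10^5)$. ∎

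## 7. Proofs of the corollaries

*Proof of Corollary 1.* Take $\varepsilon=1/(3C)$. We may replace $\mathbb P^N$ by the linear span of $X$. If $i\ge n$, then $X$ is a linear space or a quadric by the Kobayashi–Ochiai theorem [KO].

Otherwise $1\le n-i\le n/(3C)$, and so $i\ge3(n+1)/4$. For a nondegenerate $X$ with $\operatorname{Pic}X=\mathbb ZH$ and index in this range, the proof of [IR, Proposition 3.6(2)] shows unconditionally that $i\le(2n-c+1)/2$. Thus
$$c\le2(n-i)+1\le3(n-i)\le n/C,$$
and the Main Theorem applies. ∎

*Proof of Corollary 2.* The bundle $\mathcal N^*$ is a quotient of $\bigoplus\mathcal O_X(-d_j)$. Taking $c$-th exterior powers gives $s+c\le d_1+\dots+d_c\le N+1$. So $s\le n+1$, and the Main Theorem applies. ∎
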